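# Chaos in the Lugiato–Lefever equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lugiato–Lefever equation on a circle, that is, the focusing cubic Schrödinger equation with linear damping and constant forcing, has positive topological entropy and exponentially many time-periodic solutions. This holds for every anomalous dispersion coefficient, every sufficiently large detuning $\zeta$, and every pump strength with $K\zeta^{1/2}\le f\le\zeta^{3/2-a}$. The solutions are trains of bright solitons whose phases slip by $\pm2\pi$ in a prescribed order. The proof uses no genericity hypothesis and no computer assistance.

## 1. Introduction

The Lugiato–Lefever equation

$$iU_T=-dU_{XX}+\zeta U-|U|^2U-iU+if,\qquad X\in\mathbb R/2\pi\mathbb Z,\quad d,f>0,\tag{1}$$

is the standard model of a driven Kerr resonator. It generates a flow on $H^1$ with a compact global attractor [6, 17]. Chaos in (1) has been seen numerically since the 1980s [14]. To my knowledge it has not been proved for any parameter values.

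### Previous results

- Li, McLaughlin, Shatah and Wiggins [12] constructed homoclinic orbits for a variant of (1) with a regularized diffusion term. Li [11] obtained horseshoes for variants with regularized or true diffusion. These horseshoes lie near homoclinic orbits that occur on a codimension-one parameter set, and they are conditional on unverified genericity assumptions.
- For (1) itself, the known constructions concern stationary solutions. Bengel and de Rijk [2] obtain stable periodic trains with any number of solitons per period. Bengel [1] describes the drift of a stationary wave under an added transport term.
- Godey [7] notes that no time-periodic solutions bifurcate from the constant states, and leaves their construction open. Gelash et al. [5] compute unstable periodic orbits numerically.
- Chaos has been proved for some parabolic equations. Turaev and Zelik [16] use soliton interactions for Ginzburg–Landau equations. Computer-assisted proofs cover the Kuramoto–Sivashinsky [19] and Navier–Stokes [3] equations. Equation (1) has no parabolic smoothing, and all its Fourier modes are damped at the same rate.

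### The new result

**Theorem 1.** *There are absolute constants $K,c>0$ with the following property. For every $d>0$ and $a\in(0,1)$ there is $\zeta_0$ such that, whenever*

$$\zeta\ge\zeta_0,\qquad K\zeta^{1/2}\le f\le\zeta^{3/2-a},$$

*equation (1) has a compact invariant set $\Lambda\subset H^1(\mathbb R/2\pi\mathbb Z)$ such that:*

1. *The flow on $\Lambda$, and hence on the global attractor, has topological entropy at least $cf^{1/2}\zeta^{1/4}$.*
2. *For all large $T$, the set $\Lambda$ contains at least $\exp(cf^{1/2}\zeta^{1/4}T)$ nonstationary periodic solutions of period at most $T$, distinct modulo translations in space and time.*

For large $\zeta$, equation (1) has three constant states when $f$ lies between approximately $\zeta^{1/2}$ and $(4\zeta^3/27)^{1/2}$. On a logarithmic scale, the theorem thus covers essentially the whole bistable range. We do not claim that $\Lambda$ is attracting.

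### Method

We start from the idea of [2]: treat (1) as a perturbed Schrödinger equation, build solutions from well-separated bright solitons, and use the fact that damping shifts the Hamiltonian spectrum rigidly to the left. We choose the separation so that the tail interaction is as strong as the pump. The soliton phases then behave like coupled pendula, as formal soliton perturbation theory suggests [9, 10]. The homoclinic gluing that [2] performs in space can now be performed in time.

There are two obstacles. First, radiation is damped much more slowly than the pendula move. We control it for all time with an adiabatic invariant (§4–5). Second, the pendulum energy is a neutral direction, which damping steadily drains. We replenish it by phase slips (§6–7).

## 2. Scaling and a more precise theorem

Put $t=\zeta T$, $x=\sqrt{\zeta/d}\,X$ and $U=i\sqrt{2\zeta}\,u$. Then

$$u_t=F(u):=i(u_{xx}-u+2|u|^2u-h)-\gamma u,\qquad \gamma=\frac1\zeta,\quad h=\frac{f}{\sqrt2\,\zeta^{3/2}}.\tag{2}$$

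We study (2) on $(0,\ell)$ with Neumann conditions. Solutions extend by reflection to even $2\ell$-periodic solutions. Define $\delta,\Gamma,\kappa>0$ by

$$\delta^2=2\pi h,\qquad \Gamma\delta^2=4\gamma,\qquad \kappa\delta^2=32e^{-\ell}.$$

For $n=2m+1$, a *block* is a word $(-1,s_1,-s_1,\dots,s_m,-s_m)$ with $s_i\in\{\pm1\}$.

**Theorem 2.** *There are absolute constants $\kappa_0,\Gamma_0,T_*>0$ with the following property. Let $N\ge3$ be an integer and suppose*

$$\delta\le\delta_0(N),\qquad|\kappa-\kappa_0|\le\Gamma_0,\qquad\Gamma\le\Gamma_0,\qquad\gamma\ge\delta^N.$$

*Then there are an odd $n\ge3$ and a compact invariant set $\Lambda\subset H^1(0,\ell)$ such that:*

*(a) Each element of $\Lambda$ is uniformly within $C_N\delta$ of $e^{i\theta_1}\operatorname{sech}x+e^{i\theta_2}\operatorname{sech}(\ell-x)$ for some $\theta_1\in\mathbb R$ and $|\theta_2|\le1$.*

*(b) For every bi-infinite concatenation $(\sigma_i)$ of blocks there are a solution in $\Lambda$ and times $t_i\to\pm\infty$ as $i\to\pm\infty$, with $0<t_{i+1}-t_i\le T_*/\delta$, such that a continuous branch of the argument satisfies*

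$$|\arg u(0,t_i)-\pi-2\pi k_i|\le\tfrac15,\qquad k_0=0,\quad k_{i+1}=k_i+\sigma_i.$$

*If the sequence of blocks is periodic, the solution can be chosen periodic.*

*(c) The entropy on $\Lambda$ is at least $\delta/(5T_*)$. For large $t$, the set $\Lambda$ contains at least $e^{\delta t/(5T_*)}$ nonstationary periodic solutions of period at most $t$ whose extensions are distinct modulo translations.*

**Proof of Theorem 1 from Theorem 2.** We have

$$\delta^2=\sqrt2\,\pi f\zeta^{-3/2},\qquad\Gamma=\frac{2\sqrt{2\zeta}}{\pi f}.$$

So $\Gamma\le\Gamma_0$ if $K$ is large. Also $\delta^2\le\sqrt2\pi\zeta^{-a}$, so $\gamma\ge\delta^N$ for fixed $N>2/a$ and large $\zeta$.

Let $\ell_*=\log(32/(\kappa_0\delta^2))=O(\log\zeta)$. Set $j=\lfloor\pi\sqrt{\zeta/d}/\ell_*\rfloor$ and $\ell=\pi\sqrt{\zeta/d}/j$. Then $2\ell$ divides the rescaled circumference, and $\ell-\ell_*=O(\ell_*^2\sqrt{d/\zeta})\to0$. Hence $\kappa\to\kappa_0$ uniformly in $f$, and Theorem 2 applies. Returning to the time $T$ multiplies rates by $\zeta$, and $\zeta\delta$ is a constant multiple of $f^{1/2}\zeta^{1/4}$. ∎

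### Conventions

We regard $L^2=L^2((0,\ell);\mathbb C)$ as a real Hilbert space, with

$$\langle u,v\rangle=\operatorname{Re}\int u\bar v,\qquad \|u\|^2=\langle u,u\rangle,\qquad\Omega(u,v)=\langle iu,v\rangle.$$

Operators are real-linear. Let $L_0=1-\partial_x^2$, with Neumann domain $\mathcal D\subset H^2$. We have $F(u)=-i\nabla H(u)-\gamma u$, where

$$H(u)=\int\tfrac12\left(|u_x|^2+|u|^2-|u|^4\right)+h\operatorname{Re}u.$$

Solutions in $H^1$ satisfy the standard energy identity

$$\frac{d}{dt}H(u)=-2\gamma H(u)+\gamma\int\left(|u|^4+h\operatorname{Re}u\right).\tag{3}$$

By Gronwall's inequality, solutions that are bounded in $L^\infty$ depend continuously on their data in $L^2$.

In §3–5 we assume $\kappa_0/2\le\kappa\le2\kappa_0$, $\Gamma\le1$, $\gamma\ge\delta^N$, and $\delta$ small. Thus $\ell=O(\log(1/\delta))$. Sobolev constants on $(0,\ell)$ are uniform in $\ell\ge1$.

Let $z=(\theta,p)\in Z=(\mathbb R/2\pi\mathbb Z)^2\times[-3,3]^2$. For a function of $z$, the notation $O(\cdot)$ bounds the function *and each of its $z$-derivatives*. Constants may depend on $N$ and on the order of the derivative, but not on $\delta,\Gamma,\ell$.

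## 3. An approximately invariant two-soliton manifold

The soliton $Q_\omega=\sqrt\omega\operatorname{sech}(\sqrt\omega x)$ solves $Q''-\omega Q+2Q^3=0$, and $\int_0^\infty Q_\omega^2=\sqrt\omega$. Put $\omega_j=1+\delta p_j$ and

$$q_1(x)=\sum_{k\in\mathbb Z}Q_{\omega_1}(x-2k\ell),\qquad q_2(x)=\sum_{k\in\mathbb Z}Q_{\omega_2}(x-\ell-2k\ell),$$

$$\Phi_j=e^{i\theta_j}q_j,\qquad\Phi^\circ=\Phi_1+\Phi_2-h\in\mathcal D.$$

Since $\delta\ell\le1$, on $[0,\ell]$ we have

$$|\partial_{\omega_1}^k\partial_x^lq_1|\le C(1+x)^ke^{-x},\tag{4}$$

and the reflected bound for $q_2$.

Call a smooth map $\Phi:Z\to\mathcal D$ *admissible* if $\Phi-\Phi^\circ=O(\delta^2)$ in $H^2$. For such a map, set

$$\psi_{\theta_j}=\partial_{\theta_j}\Phi,\qquad\psi_{p_j}=\delta^{-1}\partial_{p_j}\Phi.$$

These four vectors $\psi_a$ are $O(1)$ in $H^2$. By (4),

$$\Omega(\psi_{\theta_j},\psi_{p_j})=-\tfrac14+O(\delta),\qquad\Omega(\psi_{\theta_1},\psi_{\theta_2})=O(\ell\delta^2),\tag{5}$$

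and the remaining pairings, up to antisymmetry, are $O(\delta)$.

Let $P=P(z)$ be the projection along the span of the $\psi_a$ onto their $\Omega$-orthogonal complement. By (5), $P=O(1)$ on $L^2$, $H^1$ and $\mathcal D$. It is $\Omega$-symmetric, that is, $Pi=iP^*$. Finally, write $DF(\Phi)=A-\gamma$, where

$$A=-iL,\qquad Lw=L_0w-4|\Phi|^2w-2\Phi^2\bar w.$$

Since $L$ is symmetric, $\Omega(Av,w)=-\Omega(v,Aw)$.

**Lemma 3.** *For admissible $\Phi$, put $\tilde L=P^*LP+(1-P)^*(1-P)$. Then $\tilde L-L_0$ is symmetric and $O(1)$ as an operator on $L^2$, and*

$$\langle\tilde Lw,w\rangle\ge c\|w\|_{H^1}^2.$$

*The operator $\tilde A=-i\tilde L$ commutes with $P$ and equals $PA$ on $P\mathcal D$. Its inverse is $O(1)$ from $L^2$ to $\mathcal D$.*

*Proof.* The first assertion holds because $L(1-P)$, and hence its adjoint, is $O(1)$ on $L^2$.

We use Weinstein's coercivity theorem [18]. For even real $w_1,w_2\in H^1(\mathbb R)$, with $Q=Q_1$ and $\dot Q=\partial_\omega Q_\omega|_{\omega=1}$, it gives

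$$\langle(1-\partial_x^2-6Q^2)w_1,w_1\rangle+\langle(1-\partial_x^2-2Q^2)w_2,w_2\rangle\ge c\|w_1+iw_2\|_{H^1}^2-C\langle w_1,Q\rangle^2-C\langle w_2,\dot Q\rangle^2.$$

Choose cutoffs with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ on $[0,\ell/3]$, $\chi_1=0$ on $[2\ell/3,\ell]$, and $|\chi_j'|\le C/\ell$. Then

$$\langle Lv,v\rangle\ge\sum_j\langle L\chi_jv,\chi_jv\rangle-C\ell^{-2}\|v\|^2.$$

On the support of $\chi_1$ we have $\Phi=e^{i\theta_1}Q+o(1)$ uniformly as $\delta\to0$. Apply Weinstein's inequality to the even extension $w_1+iw_2$ of $e^{-i\theta_1}\chi_1v$. If $v=Pv$, the two scalar products on its right side are $o(1)\|v\|$. The same argument applies at $x=\ell$.

Hence $\langle Lv,v\rangle\ge c\|v\|_{H^1}^2$ when $v=Pv$. On the range of $1-P$, the $L^2$ and $H^1$ norms are uniformly equivalent by (5). This proves coercivity of $\tilde L$. The remaining assertions follow from $Pi=iP^*$ and elliptic regularity. ∎

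**Lemma 4.** *There are an admissible $\Phi$ and a smooth vector field $g$ on $Z$ such that*

$$\rho:=F(\Phi)-\delta\,D\Phi\,g=O(\delta^{4N+3})\quad\text{in }L^2,$$

$$g_{\theta_j}=p_j+O(\delta),\qquad g_{p_j}=-\sin\theta_j+\kappa\sin(\theta_j-\theta_{3-j})-\Gamma+O(\ell\delta).\tag{6}$$

*Proof.* A superscript $\circ$ marks objects associated with $\Phi^\circ$. Start with $g^\circ=(p,0)$. The soliton equation and (4) give, in $L^2$,

$$\rho^\circ=2i\left(|\Phi^\circ|^2\Phi^\circ-|\Phi_1|^2\Phi_1-|\Phi_2|^2\Phi_2\right)-\gamma\Phi^\circ+O(\delta^4)=O(\delta^2),$$

$$A^\circ\psi^\circ_{\theta_j}=O(\delta),\qquad A^\circ\psi^\circ_{p_j}=\psi^\circ_{\theta_j}+O(\delta).\tag{7}$$

For example, $q_1^2q_2\le Ce^{-\ell}e^{-x}$.

Suppose that $\Phi$ is admissible, $g=O(1)$, and $\rho=O(\delta^k)$ with $k\ge2$. Write $(1-P^\circ)\rho=\sum_a c_a\psi_a^\circ$ and put

$$w=-(\tilde A^\circ)^{-1}P^\circ\rho,\qquad\Phi^+=\Phi+w,\qquad g^+=g+(\delta^{-1}c_\theta,\delta^{-2}c_p).$$

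Then $w=P^\circ w=O(\delta^k)$ in $H^2$, and $g^+-g=O(\delta^{k-2})$. The new residual is

$$\rho^+=(1-P^\circ)A^\circ w+\left[F(\Phi+w)-F(\Phi)-A^\circ w\right]-\delta D(\Phi-\Phi^\circ)(g^+-g)-\delta\,Dw\,g^+.$$

The first term is $O(\delta^{k+1})$ by (7), because $\Omega(A^\circ w,\psi_a^\circ)=-\Omega(w,A^\circ\psi_a^\circ)$. The bracket is $O(\delta^{k+2})$. The last two terms are $O(\delta^{k+1})$. Finitely many steps therefore give the required residual.

All steps after the first change $g$ by $O(\delta)$. In the first step, $g_\theta$ changes by $O(\delta)$, and (5) gives $c_{p_1}=4\langle\Phi_1,\rho^\circ\rangle+O(\delta^3)$. Expanding the cubic term about $\Phi_1$ gives

$$\langle\Phi_1,\rho^\circ\rangle=2\int q_1^3\operatorname{Im}\left(e^{i\theta_1}(\bar\Phi_2-h)\right)-\gamma+O(\delta^3).$$

By (4), and since $\operatorname{sech}y=2e^{-y}+O(e^{-3y})$ for $y\ge0$,

$$\int q_1^3=\frac\pi4+O(\delta),\qquad\int q_1^3q_2=4e^{-\ell}\int_0^\infty\operatorname{sech}^3x\cosh x\,dx+O(\ell\delta^3)=4e^{-\ell}+O(\ell\delta^3).$$

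Thus

$$c_{p_1}=32e^{-\ell}\sin(\theta_1-\theta_2)-2\pi h\sin\theta_1-4\gamma+O(\ell\delta^3).$$

This is (6) for $j=1$, and $j=2$ is symmetric. ∎

From now on $\Phi$ and $g$ are those of Lemma 4.

## 4. An adiabatic invariant for the radiation

The natural energy $\langle Lv,v\rangle$ has coefficients that vary at rate $\delta$, far above the damping rate $\gamma$. We replace it by a form that is conserved to high order. The construction adapts the resolvent expansion of adiabatic projectors [13, 15].

In this section and the next, a prime on an operator denotes the derivation $\delta g\cdot\nabla_z$.

**Lemma 5.** *Let $\mathcal L(z)=L_0+V(z)$, where $V=O(1)$ is symmetric on $L^2$ and $\langle\mathcal Lw,w\rangle\ge c\|w\|_{H^1}^2$. Put $\mathcal A=-i\mathcal L$. There are quadratic forms $\mathcal N_z$, smooth in $z$, with*

$$C^{-1}\|v\|^2\le\mathcal N_z(v)\le C\|v\|^2$$

*and the following property. If $z(t)$ is $C^1$, $y$ is continuous in $L^2$, and $v$ is a mild solution of $v_t=\mathcal A(z)v-\gamma v+y$, then*

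$$\frac d{dt}\mathcal N_z(v)\le-2\gamma\mathcal N_z(v)+C\left(\delta^{N+1}+|\dot z-\delta g|\right)\|v\|^2+C\|v\|\|y\|.\tag{8}$$

*Proof.* **The form.** For real $s$, let $G=\mathcal A-s=-i(\mathcal L-is)$. Since $\langle iw,w\rangle=0$, the Lax–Milgram lemma shows that $R=G^{-1}:L^2\to H^1$ is bounded uniformly in $s$. Its range is $\mathcal D$. The identity

$$\langle Gw,w\rangle=\langle-iVw,w\rangle-s\|w\|^2$$

also gives $\|R\|_{L^2\to L^2}\le C\langle s\rangle^{-1}$, where $\langle s\rangle=1+|s|$. We have $\partial_sR=R^2$, and all $z$-derivatives of $R$ of positive order are $O(\langle s\rangle^{-2})$. Define

$$r_0=R,\qquad r_k=Rr_{k-1}',\qquad r=\sum_{k=0}^Nr_k,\qquad\mathcal N_z(v)=\frac1\pi\int_{\mathbb R}\Omega(v,rv)\,ds.$$

For $k\ge1$ we have $r_k=O(\delta^k\langle s\rangle^{-3})$. These terms contribute at most $C\delta\|v\|^2$.

**Positivity.** For the leading term,

$$\Omega(v,Rv)=\Omega(GRv,Rv)=\langle\mathcal LRv,Rv\rangle\asymp\|Rv\|_{H^1}^2.$$

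Let $R^0=(-iL_0-s)^{-1}$. The identities $R-R^0=R\,iVR^0=R^0\,iVR$ show that $\|Rv\|_{H^1}\asymp\|R^0v\|_{H^1}$ uniformly in $s$. By the spectral theorem,

$$\int\|R^0v\|_{H^1}^2\,ds=\int\langle L_0(L_0^2+s^2)^{-1}v,v\rangle\,ds=\pi\|v\|^2.$$

This proves absolute convergence and the two-sided bound. The $z$-derivative of $\mathcal N_z$ is also a uniformly bounded form.

**A cancellation.** Let $G^{(j)}$ be the $j$-fold prime derivative of $G$. On $\mathcal D$, set

$$K_k=\sum_{j=0}^k\frac1{j!}(\partial_s^jr_{k-j})\,G^{(j)}.$$

Then $K_0=1$. Differentiating $Gr_0=1$ and $Gr_k=r_{k-1}'$ in $s$ gives, with $r_{-1}=0$,

$$G\,\partial_s^jr_k=j\,\partial_s^{j-1}r_k+\partial_s^jr_{k-1}'\qquad\text{for }(j,k)\ne(0,0).$$

Substitution yields $GK_k=K_{k-1}'$ for $k\ge1$. By induction, $K_k=0$ for all $k\ge1$. For $j\ge1$ the operator $G^{(j)}$ is bounded and independent of $s$, so

$$r_kG=-\partial_s\sum_{j=1}^k\frac1{j!}(\partial_s^{j-1}r_{k-j})\,G^{(j)}\qquad(k\ge1).$$

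The sum is $O(\langle s\rangle^{-1})$ and its $s$-derivative is $O(\langle s\rangle^{-2})$. Hence $\int r_kG\,ds=0$. The recursion gives

$$r'-\mathcal Ar+r\mathcal A=r_N'+\sum_{k=1}^Nr_kG,$$

and therefore

$$\int(r'-\mathcal Ar+r\mathcal A)\,ds=\int r_N'\,ds=O(\delta^{N+1}).\tag{9}$$

**Conclusion.** If $v$ is $C^1$ with values in $\mathcal D$, differentiate $\mathcal N_z(v)$. The identity $\Omega(\mathcal Av,rv)=-\Omega(v,\mathcal Arv)$ and (9) give (8).

For a mild solution, apply this to the spectral truncations $\mathbf 1_{[0,\lambda]}(L_0)v$. Since $V$ is bounded, they solve the same equation with forcing that converges to $y$ in $L^2$, locally uniformly in time. Let $\lambda\to\infty$. ∎

## 5. Reduction to coupled pendula for all time

The operators $P$ and $P'$ are $\Omega$-symmetric, so $i[P',P]$ is symmetric. It is also $O(\delta)$. By Lemma 3, we may apply Lemma 5 to

$$\mathcal L=\tilde L+i[P',P],\qquad\mathcal A=\tilde A+[P',P].$$

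Let $\mathcal N_z$ be the resulting form, and put $\nu=3N+2$. Define

$$E_\kappa(z)=\tfrac12|p|^2-\cos\theta_1-\cos\theta_2+\kappa\cos(\theta_1-\theta_2),\qquad\mathcal E(z)=-4\delta^{-2}H(\Phi(z))+\text{const},$$

with the constant chosen so that $\mathcal E(0)=E_\kappa(0)$.

**Proposition 6.** *We have $\|\mathcal E-E_\kappa\|_{C^1(Z)}\le C\ell\delta$. Suppose that $u(0)=\Phi(z_0)+v_0$, where $z_0\in\operatorname{int}Z$ and*

$$P(z_0)v_0=v_0,\qquad\mathcal N_{z_0}(v_0)\le\delta^{2\nu},\qquad\|\partial_xv_0\|\le2\delta^{-N}.$$

*Then $u(t)=\Phi(z(t))+v(t)$ with $z\in C^1$, and for as long as $z(t)\in\operatorname{int}Z$,*

$$P(z)v=v,\qquad\mathcal N_z(v)\le\delta^{2\nu},\qquad\|v_x\|\le e^{-\gamma t}\|\partial_xv_0\|+C.\tag{10}$$

*In the slow time $\tau=\delta t$,*

$$\left|\frac{dz}{d\tau}-g(z)\right|\le C\delta^{3N},\qquad\left|\frac d{d\tau}\big(\mathcal E+\Gamma(\theta_1+\theta_2)\big)+\frac{\Gamma\delta}2|p|^2\right|\le C\Gamma\ell\delta^2.\tag{11}$$

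*The pair $(z(t),v(t))$ is continuous in $(t,z_0,v_0)$, with the $L^2$ topology on $v_0$ and $v$.*

*Proof.* **The radiation.** Write $\dot z=\delta g+(\mu_\theta,\delta^{-1}\mu_p)$ and $v=u-\Phi(z)$. In the dual of $\mathcal D$,

$$v_t=Av-\gamma v+\mathcal R(v)+\rho-\sum_a\mu_a\psi_a,$$

where $\|\mathcal R(v)\|\le C\|v\|_\infty\|v\|$ if $\|v\|_\infty\le1$.

Work on the maximal interval on which $\mathcal N_z(v)<4\delta^{2\nu}$ and $\|v_x\|<3\delta^{-N}$. There,

$$\|v\|_\infty\le C\|v\|^{1/2}\|v\|_{H^1}^{1/2}\le C\delta^{N+1}.$$

Requiring $\frac d{dt}\Omega(v,\psi_a)=0$ gives a linear system for $\mu$. Its matrix differs from the invertible matrix in (5) by at most $C\delta^{-1}\|v\|$. Its right side is at most $C(\|v\|+\|\rho\|)$, since $\Omega(Av,\psi_a)=-\Omega(v,A\psi_a)$.

This defines an ODE for $z$ that preserves $Pv=v$. It is smooth in $z$ and continuous in $u\in L^2$ on $L^\infty$-bounded sets, which gives the continuity assertion. It also gives $|\dot z-\delta g|\le C\delta^{\nu-1}$, the first part of (11).

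Now $v_t=Pv_t+\dot Pv$. Also $P'v=[P',P]v$, because $PP'P=0$. Hence

$$v_t=\mathcal Av-\gamma v+y,\qquad y=P(\mathcal R(v)+\rho)+(\dot P-P')v,\qquad\|y\|\le C\delta^{\nu+N+1}.$$

By (8),

$$\frac d{dt}\mathcal N_z(v)\le-2\gamma\mathcal N_z(v)+C\delta^{N+1}\delta^{2\nu}.$$

Since $\gamma\ge\delta^N$, the bound $\mathcal N_z(v)\le\delta^{2\nu}$ is preserved.

The solution is bounded in $L^2\cap L^\infty$, so $H(u)-\frac12\|u_x\|^2$ and the integral in (3) are bounded. Thus $\|u_x(t)\|^2\le e^{-2\gamma t}\|u_x(0)\|^2+C$. This proves (10) and closes the bootstrap.

**The energy.** We have $\nabla H(\Phi)=i(\delta D\Phi\,g+\gamma\Phi+\rho)$. For a bounded vector $\xi$ it follows that

$$d\mathcal E\,\xi=-4\delta^{-1}\Omega(D\Phi\,g,D\Phi\,\xi)-\Gamma\,\Omega(\Phi,D\Phi\,\xi)+O(\delta^{4N+1}).\tag{12}$$

By (4),

$$\Omega(\Phi,D\Phi\,\xi)=\sum_j\sqrt{\omega_j}\,\xi_{\theta_j}+O(\ell\delta^2).$$

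By (5), the first term in (12) is $g_\theta\cdot\xi_p-g_p\cdot\xi_\theta+O(\ell\delta)$. With (6), this gives $d\mathcal E=dE_\kappa+O(\ell\delta)$.

For $\xi=g$ the first term in (12) vanishes exactly. Along the solution, therefore,

$$\frac d{d\tau}\big(\mathcal E+\Gamma(\theta_1+\theta_2)\big)=-\Gamma\sum_j(\sqrt{\omega_j}-1)g_{\theta_j}$$

up to an error of at most $C(\Gamma\ell\delta^2+\delta^{3N})$. Since $\sqrt{\omega_j}-1=\delta p_j/2+O(\delta^2)$ and $\delta^{3N}\le\Gamma\delta^2$, the second part of (11) follows. ∎

## 6. A horseshoe for the limiting pendula

Consider the Hamiltonian system with energy $E_\kappa$, in the time $\tau$. At $\kappa=0$, the first pendulum has the separatrices $\sigma\Theta(\tau)$, where $\sigma=\pm1$ and $\Theta=2\arcsin\tanh\tau$. The second has small oscillations

$$\varphi(\tau)=\epsilon\sin(\varpi\tau)+O(\epsilon^3),\qquad\varpi=1+O(\epsilon^2).$$

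The Melnikov functions are

$$\mathcal M_\sigma(s)=\int_{\mathbb R}2\sigma\operatorname{sech}\tau\,\sin\big(\sigma\Theta(\tau)-\varphi(\tau+s)\big)\,d\tau.$$

We use the Melnikov theorem of Holmes and Marsden [8] in the following form. If $\mathcal M_\sigma$ has a simple zero, then for small $\kappa>0$ the continuation of the hyperbolic periodic orbit $(\theta_1,\theta_2)=(\pi,\varphi)$ has a homoclinic orbit that is transverse within its energy level. As $\kappa\to0$ this orbit approaches the unperturbed homoclinic manifold, and its $\theta_1$-component tends uniformly to $\sigma\Theta$.

We have

$$\operatorname{sech}\tau\cos\Theta=-\partial_\tau^2\operatorname{sech}\tau,\qquad\int_{\mathbb R}\operatorname{sech}\tau\cos(\varpi\tau)\,d\tau=\pi\operatorname{sech}(\pi\varpi/2).$$

Hence

$$\mathcal M_\sigma(s)=-2\pi\sigma\epsilon\operatorname{sech}(\pi/2)\sin(\varpi s)+O(\epsilon^2)\quad\text{in }C^1.$$

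Both functions have simple zeros when $\epsilon$ is small. Fix such an $\epsilon<1/2$, and let $E_0$ be the energy of the unperturbed periodic orbit. Then fix a small $\kappa_0$ and write $E=E_{\kappa_0}$.

The hyperbolic periodic orbits form a smooth family for $E$ near $E_0$. Their action

$$W(E)=\oint p\cdot d\theta=\oint|p|^2\,d\tau>0$$

is strictly increasing, because $dW/dE$ is the period. Put $W_0=W(E_0)$.

### Rectangles

On the section $\Sigma=\{\theta_2=0,\ p_2>0\}$, take a small box chart $(\alpha,\beta,E)$ that straightens the local unstable and stable manifolds. The return map, called a *loop*, has the form

$$\Pi_0(\alpha,\beta,E)=(\lambda_u\alpha,\lambda_s\beta,E).$$

Here $\lambda_u,\lambda_s$ are smooth functions. For $|\alpha|,|\beta|\le\varrho$ and $E$ near $E_0$, they satisfy $\lambda_u>\lambda$ and $0<\lambda_s<\lambda^{-1}$ for a constant $\lambda>1$. We take $\varrho$ so small that the images remain in the chart.

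The homoclinic orbit with sign $\sigma$ passes through a point $(\alpha_\sigma,0,E_0)$ and later through $(0,\beta_\sigma,E_0)$, with $|\alpha_\sigma|,|\beta_\sigma|<\varrho$. The flow defines a map $\Pi_\sigma$ between neighbourhoods of these points in $\Sigma$, called a *slip*. Transversality says that $\partial_\alpha(\alpha\circ\Pi_\sigma)\ne0$ at the first point.

We can therefore choose $\varrho_1,\varrho_2,\varrho_3,b>0$ and sets

$$B_\sigma=\{|\alpha-\alpha_\sigma|\le\varrho_1,\ |\beta|\le\varrho_2\}\subset(-\varrho,\varrho)^2,\qquad J=[E_0-4b,E_0+4b],$$

such that, for $E\in J$, the slip maps $B_\sigma$ into $(-\varrho,\varrho)^2$. It maps one vertical side into $\{\alpha>\varrho_3\}$ and the other into $\{\alpha<-\varrho_3\}$.

By making all these choices small, we also arrange the following:

- Along loops, $|\theta_1-\pi|<1/20$.
- Along slips, $\theta_1$ is within $1/20$ of a segment of $\sigma\Theta$, modulo $2\pi$.
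- Throughout, $|\theta_2|<3/4$ and $|p_j|<5/2$.

For an integer $M$, put

$$D_k=\{|\alpha|\le\varrho\lambda^{k-M},\ |\beta|\le\varrho\lambda^{1-k}\},\qquad1\le k\le M.$$

Say that a rectangle *covers* another under a map if, for all $E\in J$:

- the $\beta$-coordinate of the image lies strictly inside the $\beta$-range of the target; and
- the images of the two vertical sides lie strictly on opposite sides of the $\alpha$-range of the target.

For large $M$ and all $\sigma,\hat\sigma\in\{\pm1\}$, we have the coverings

$$B_\sigma\xrightarrow{\Pi_\sigma}D_1\xrightarrow{\Pi_0}D_2\xrightarrow{\Pi_0}\cdots\xrightarrow{\Pi_0}D_M\xrightarrow{\Pi_0}B_{\hat\sigma}.\tag{13}$$

Each arrow is a *step*. These $M+1$ steps make up the *symbol* $\sigma$.

For a loop starting in $D_k$ at energy $E_k\in J$,

$$\left|\int|p|^2d\tau-W(E_k)\right|\le C(\lambda^{k-M}+\lambda^{1-k}).$$

For a slip the integral is bounded. So the sum of these integrals over a symbol differs from $\sum_{k=1}^MW(E_k)$ by at most a constant $C_0$ that is independent of $M$. Fix $M$ so large that (13) holds and

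$$M\,|W(E_0\pm b)-W_0|\ge C_0+2.\tag{14}$$

Every constant in this section is absolute.

## 7. Proof of Theorem 2

### Step 1. The steps for the PDE

By Proposition 6, $dz/d\tau$ differs from the Hamiltonian vector field of $E$ by at most

$$C(\Gamma+|\kappa-\kappa_0|)+C_N\ell\delta,$$

with $C$ absolute. On the chart, the function

$$\tilde E=\mathcal E+\Gamma(\theta_1-\pi),\qquad\theta_1\text{ taken near }\pi,$$

is equally close to $E$ in $C^1$. We take $\Gamma_0$ small and absolute, and then $\delta_0(N)$ small. We can then use $(\alpha,\beta,\tilde E)$ as coordinates.

Start the PDE with $z_0$ in a source rectangle of (13), with $\tilde E\in J$, and with any $v_0$ allowed in Proposition 6. During the corresponding step, $z(\tau)$ is $C^1$-close to the pendulum orbit. It therefore stays in $\operatorname{int}Z$ and crosses $\Sigma$ transversally, exactly once near the pendulum's arrival time. This crossing defines the end of the step, and it depends continuously on the data.

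The strict covering inequalities persist. The bounds on $\theta_1$ persist with $1/10$ in place of $1/20$, and $|\theta_2|\le1$. In slow time, each step lasts at least an absolute constant $c>0$, and each symbol at most an absolute constant $T_*$.

By (11), the energy change in a step is

$$\Delta\tilde E=-\Gamma\left(2\pi\sigma+\tfrac\delta2S\right).\tag{15}$$

Here $\sigma=0$ for a loop, and $S$ is within $C_N\ell\delta$ of $\int|p|^2d\tau$. For small $\Gamma_0$ and $\delta$, the sum over the steps of a symbol satisfies

$$\Big|\sum S-\sum_{k=1}^MW(\tilde E_k)\Big|\le C_0+1,\tag{16}$$

where $\tilde E_k\in J$ are the starting energies of its loops.

Choose an odd $n=2m+1$ with

$$\left|n-\frac{4\pi}{\delta MW_0}\right|\le1.\tag{17}$$

With this choice, the one net slip in a block balances the dissipation at energy $E_0$.

### Step 2. A fixed point

We use covering relations in the spirit of [20], with the energy and the radiation as additional variables.

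Choose $C_*$ such that $\|v\|^2\le C_*^2\mathcal N_z(v)$ for all $z$ and $v$. The set

$$\mathcal V=\{w\in H^1:\ \|w\|\le C_*\delta^\nu,\ \|w_x\|\le\delta^{-N}\}$$

is convex and compact in $L^2$. For $w\in\mathcal V$, put

$$v_0(z,w)=\frac{P(z)w}{\max\{1,\ \delta^{-\nu}\mathcal N_z(P(z)w)^{1/2}\}}.$$

This is continuous in $(z,w)$, satisfies the hypotheses of Proposition 6, and has $\|\partial_xv_0\|\le\delta^{-N}+1$. At the end of a step, (10) gives

$$\|v_x\|\le e^{-c\delta^{N-1}}(\delta^{-N}+1)+C\le\delta^{-N}.$$

So the outgoing $v$ lies in $\mathcal V$.

Fix a cyclic word of $j$ blocks, and index its $jn(M+1)$ steps cyclically by $l$. Let $B^l$ be the source rectangle of step $l$. Put $I=[E_0-3b,E_0+3b]$. Let $J_l=I$ if step $l$ begins a block, and $J_l=J$ otherwise.

Given

$$(\alpha_l,\beta_l,\tilde E_l,w_l)_l\in\prod_l(B^l\times J_l\times\mathcal V),$$

let $z_l\in\Sigma$ have coordinates $(\alpha_l,\beta_l,\tilde E_l)$. Run step $l$ from $\Phi(z_l)+v_0(z_l,w_l)$, and call the outcome $(\alpha_l^+,\beta_l^+,\tilde E_l^+,v_l^+)$.

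Let $\varsigma_l=1$ if the right side of $B^l$ is mapped to the right of $B^{l+1}$, and $\varsigma_l=-1$ otherwise. Define a self-map of the product by

$$\alpha_l^{\rm new}=\big[\alpha_l-\varsigma_l(\alpha_l^+-\alpha_{l+1})\big],\qquad\beta_{l+1}^{\rm new}=\beta_l^+,\qquad\tilde E_{l+1}^{\rm new}=[\tilde E_l^+],\qquad w_{l+1}^{\rm new}=v_l^+.$$

Square brackets denote the nearest-point projection onto the relevant interval. The map is continuous, so Schauder's theorem gives a fixed point.

### Step 3. The fixed point is a periodic solution

At the right endpoint of the $\alpha_l$-interval, the covering property gives $\varsigma_l(\alpha_l^+-\alpha_{l+1})>0$. This is incompatible with being fixed. The left endpoint is excluded in the same way. Thus $\alpha_l$ is interior, and $\alpha_l^+=\alpha_{l+1}$.

Next we show that the energy projections are inactive. A block starts at an energy $\tilde E_{\rm in}\in I$, and the partial sums of its symbols lie in $\{0,-1,-2\}$. As long as no projection has acted, (15)–(17) give

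$$|\tilde E_l^+-\tilde E_{\rm in}|\le C_1\Gamma$$

within the block, with $C_1$ absolute. Require $C_1\Gamma_0\le b$. By induction, all energies in the block lie in $J$, and no projection acts inside it. The total change over the block is

$$\Gamma\Big(2\pi-\frac\delta2\sum_{\rm block}S\Big).\tag{18}$$

There are three cases.

- If $|\tilde E_{\rm in}-E_0|\le2b$, the final energy lies in $I$.
- If $\tilde E_{\rm in}>E_0+2b$, all energies in the block exceed $E_0+b$. By (14), (16) and (17),
$$\frac\delta2\sum_{\rm block}S\ge\frac{\delta n}2(MW_0+1)\ge2\pi+\frac\delta2(n-MW_0)>2\pi.$$
So (18) lies in $[-b,0)$, and the final energy lies in $I$.
- If $\tilde E_{\rm in}<E_0-2b$, the reverse inequalities show that (18) lies in $(0,b]$. Again the final energy lies in $I$.

Hence no energy projection acts, and step $l$ ends at $z_{l+1}$.

By (10), $w_{l+1}=v_l^+$ lies in the range of $P(z_{l+1})$ and satisfies $\mathcal N_{z_{l+1}}(w_{l+1})\le\delta^{2\nu}$. So $v_0(z_{l+1},w_{l+1})=w_{l+1}$, and the steps join into an exact periodic solution of (2). It follows the prescribed word and satisfies (a) and (b), where $t_i$ is the starting time of the $i$-th symbol and $t_0=0$.

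### Step 4. Compactness

Let $\Lambda$ be the $H^1$-closure of the union of all these periodic orbits. It is bounded and invariant, and it satisfies (a). We prove compactness by the energy-equation argument used in [17].

Take any sequence $u_k$ of time translates of the periodic solutions. By the Arzelà–Ascoli theorem, a subsequence converges in $C([0,\ell])$, locally uniformly in time, to a complete $H^1$-bounded solution $u$. For every such solution, (3) gives

$$H(u(0))=\gamma\int_{-\infty}^0e^{2\gamma t}\int\left(|u|^4+h\operatorname{Re}u\right)dx\,dt.$$

Therefore $H(u_k(0))\to H(u(0))$, and so $\|\partial_xu_k(0)\|\to\|\partial_xu(0)\|$. Together with weak convergence, this gives strong convergence in $H^1$. Thus $\Lambda$ is compact.

For a general sequence of blocks, take periodic approximations and extract a subsequence along which $u(0)$ and every $t_i$ converge. The limit satisfies (b).

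### Step 5. Entropy and counting

Call the numbers $\pi+2\pi k$ *levels*. For one of our periodic solutions, the lift of $\theta_1$ is within $1/10$ of level $k_i$ at time $t_i$. On $[t_i,t_{i+1}]$ it is within $1/10$ of a monotone function with values between levels $k_i$ and $k_{i+1}$. This has the following consequence.

> **Reading property.** Let $\vartheta(t)$ be continuous and within $1/2$ of $\theta_1(t)$. List in order the levels that $\vartheta$ approaches to within distance $1$, deleting consecutive repetitions. The list is exactly $(k_i)$.

Consider the $2^{mj}$ solutions belonging to the words of $j$ blocks. Their periods are at most $t^{(j)}=jnT_*/\delta$.

Suppose that the values $u(0,t)$ of two of them differ by at most $1/10$ on $[0,t^{(j)}]$. Since $|u(0,t)-e^{i\theta_1(t)}|\le C\delta$, their lifts $\theta_1$, both started near $\pi$, differ by at most $1/2$. By the reading property, the two words agree.

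Evaluation at $x=0$ is bounded on $H^1$. The $2^{mj}$ orbits are therefore separated on $[0,t^{(j)}]$ by a distance independent of $j$. The separated-set definition of entropy [4] gives

$$h_{\rm top}(\Lambda)\ge\frac{m\log2}{n}\,\frac{\delta}{T_*}\ge\frac{\log2}{3}\,\frac\delta{T_*}>\frac{\delta}{5T_*}.$$

Finally, suppose that two of these solutions differ by a translation in space and time. By (a), the spatial shift is close to a multiple of $\ell$. This multiple is even, because $\theta_1$ is unbounded while $\theta_2$ is bounded. After the time shift, the two lifts $\theta_1$ then agree to within $C\delta$, up to a constant multiple of $2\pi$. By the reading property, the words are cyclic shifts of each other.

So at least $2^{mj}/(nj)$ of the solutions are distinct modulo translations. None is stationary, and all have period at most $t^{(j)}$. Since $(\log2)/3>1/5$, this proves (c). ∎

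## References

1. L. Bengel, *Dynamics of dissipative periodic optical waves in an external potential*, arXiv:2607.26617.
2. L. Bengel, B. de Rijk, *Existence and stability of soliton-based frequency combs in the Lugiato–Lefever equation*, arXiv:2502.03189.
3. M. Cadiot, *The Navier–Stokes equations are chaotic*, arXiv:2612.09214.
4. R. Bowen, *Entropy for group endomorphisms and homogeneous spaces*, Trans. Amer. Math. Soc. 153 (1971).
5. A. Gelash, S. Deshmukh, A. Shusharin, T. M. Schneider, T. J. Kippenberg, *Periodic orbits underlying optical turbulence in the Lugiato–Lefever equation*, arXiv:2509.10283.
6. J.-M. Ghidaglia, *Finite dimensional behavior for weakly damped driven Schrödinger equations*, Ann. Inst. H. Poincaré Anal. Non Linéaire 5 (1988).
7. C. Godey, *A bifurcation analysis for the Lugiato–Lefever equation*, Eur. Phys. J. D 71 (2017).
8. P. Holmes, J. Marsden, *Horseshoes in perturbations of Hamiltonian systems with two degrees of freedom*, Comm. Math. Phys. 82 (1982), 523–544.
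9. V. Karpman, V. Solov'ev, *A perturbational approach to the two-soliton systems*, Physica D 3 (1981).
10. D. Kaup, A. Newell, *Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory*, Proc. Roy. Soc. London A 361 (1978).
11. Y. Li, *Smale horseshoes and symbolic dynamics in perturbed nonlinear Schrödinger equations*, J. Nonlinear Sci. 9 (1999); and *Existence of chaos for a singularly perturbed NLS equation*, arXiv:math/0206270.
12. Y. Li, D. McLaughlin, J. Shatah, S. Wiggins, *Persistent homoclinic orbits for a perturbed nonlinear Schrödinger equation*, Comm. Pure Appl. Math. 49 (1996).
13. G. Nenciu, *Linear adiabatic theory. Exponential estimates*, Comm. Math. Phys. 152 (1993).
14. K. Nozaki, N. Bekki, *Low-dimensional chaos in a driven damped nonlinear Schrödinger equation*, Physica D 21 (1986).
15. J. Sjöstrand, *Projecteurs adiabatiques du point de vue pseudodifférentiel*, C. R. Acad. Sci. Paris 317 (1993).
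16. D. Turaev, S. Zelik, *Analytical proof of space-time chaos in Ginzburg–Landau equations*, arXiv:1002.3406.
17. X. Wang, *An energy equation for the weakly damped driven nonlinear Schrödinger equations and its application to their attractors*, Physica D 88 (1995), 167–175.
18. M. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985), 472–491.
19. D. Wilczak, P. Zgliczyński, *A geometric method for infinite-dimensional chaos: symbolic dynamics for the Kuramoto–Sivashinsky PDE on the line*, J. Differential Equations 269 (2020).
20. P. Zgliczyński, M. Gidea, *Covering relations for multidimensional dynamical systems*, J. Differential Equations 202 (2004).
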